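\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title[Smooth boundaries]{Smooth Boundaries of Higher Rank Lattices and Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Furstenberg boundary maps of every smooth action of a higher rank lattice on a closed manifold are continuous. We deduce that a minimal action in which one element has a sink is smoothly a finite cover of a flag manifold, and that flag manifolds are the only smooth minimal strongly proximal actions. Nothing is assumed about the dimension or the topology of the manifold.
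\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $G$ is a connected semisimple Lie group with finite centre, all of whose simple factors have real rank at least two, $\Gamma$ is a lattice in $G$, and $P$ is a minimal parabolic subgroup. The basic $\Gamma$-spaces without invariant measures are the flag manifolds $G/Q$ with $P\subset Q\ne G$, such as the projective space with its action of $\mathrm{SL}_n(\Z)$. Margulis \cite{Mar} proved that the measurable factors of $G/P$ are flag manifolds, and Dani \cite{Dani} proved the same for topological factors. Gorodnik and Spatzier \cite{GS} showed that a smooth action which is a topological factor of $G/P$ is smoothly a flag manifold, provided that some element has a differentiable sink. Brown, Rodriguez Hertz and Wang \cite{BRHW3} removed this proviso.

These theorems all start from an equivariant map defined on $G/P$. The global rigidity problem is to recognise the flag manifolds when no such map is given. This has been done in the lowest possible dimension for many groups \cite{BRHW3}, and in the presence of certain invariant geometric structures \cite{Pec}. Our aim is to do it in every dimension, from the topological dynamics alone. We use the following notions.

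\begin{definition}
Let $\Gamma$ act continuously on a compact metric space $\Lambda$.
\begin{enumerate}
\item[(i)] The action is \emph{minimal} if all orbits are dense.
\item[(ii)] A fixed point $p$ of $\gamma\in\Gamma$ is a \emph{topological sink} if it has a neighbourhood $Y$ with $\operatorname{diam}(\gamma^nY)\to0$ as $n\to\infty$.
\item[(iii)] The space $\Lambda$ is a \emph{$\Gamma$-boundary} \cite{Fur} if the action is minimal and strongly proximal, that is, every orbit closure in the space $\Prob(\Lambda)$ of probability measures contains a Dirac mass.
\end{enumerate}
\end{definition}

Our main rigidity result is the following.

\begin{theorem}\label{th:main}
Let $\Gamma$ act by $C^\infty$-diffeomorphisms on a closed manifold $M$, and let $\Lambda\subset M$ be a minimal closed invariant set. The following are equivalent.
\begin{enumerate}
\item[(i)] The restriction to $\Lambda$ of some element of $\Gamma$ has a topological sink.
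\item[(ii)] Some non-empty open subset of $\Lambda$ has translates of arbitrarily small diameter.
\item[(iii)] $\Lambda$ is a $C^\infty$-submanifold of $M$, and there is a $\Gamma$-equivariant finite $C^\infty$-covering $\Lambda\to G/Q$ for some parabolic subgroup $Q\supset P$.
\end{enumerate}
Moreover, $\Lambda$ is a $\Gamma$-boundary if and only if it is a submanifold equivariantly diffeomorphic to some $G/Q$.
\end{theorem}

The case $Q=G$ corresponds to finite orbits. Taking $\Lambda=M$, we see that a minimal action with a single topological sink is a finite cover of a flag manifold. A factor of $G/P$ is minimal, has topological sinks, and is a $\Gamma$-boundary. So the semi-conjugacy assumed in the smooth factor theorems of \cite{GS,BRHW3} can be replaced by these consequences of it.

Theorem \ref{th:main} comes from a statement about arbitrary smooth actions. A \emph{boundary map} is a measurable map $\beta:G/P\to\Prob(M)$ such that $\beta(\gamma z)=\gamma_*\beta(z)$ for all $\gamma\in\Gamma$ and almost all $z$. Such maps always exist. For linear actions on projective spaces, proving that they are regular is the heart of Margulis' superrigidity theorem. We prove a non-linear counterpart.

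\begin{theorem}\label{th:cont}
Let $\Gamma$ act by $C^\infty$-diffeomorphisms on a closed manifold $M$, and let $\beta:G/P\to\Prob(M)$ be a boundary map.
\begin{enumerate}
\item[(i)] The map $\beta$ agrees almost everywhere with a weak$^*$ continuous map.
\item[(ii)] There is a $\sigma$-finite measure $\kappa$ on the space of $C^\infty$-maps $\phi:O_\phi\to M$, defined on non-empty open subsets $O_\phi$ of $G/P$, such that for almost every $z$,
\begin{equation}\label{eq:super}
\beta(z)=\int_{\{\phi:\,z\in O_\phi\}}\delta_{\phi(z)}\,d\kappa(\phi).
\end{equation}
\end{enumerate}
\end{theorem}

For a second application, let $v(G)$ be the least codimension of a proper parabolic subgroup.

\begin{corollary}\label{c:dim}
Let $\Gamma$ act by $C^\infty$-diffeomorphisms on a closed connected manifold $M$.
\begin{enumerate}
\item[(i)] Every non-empty closed invariant subset of $M$ either carries an invariant probability measure or contains a smoothly embedded disc of dimension $v(G)$.
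\item[(ii)] If $\dim M=v(G)$, then either the action preserves a continuous Riemannian metric, or there is a $\Gamma$-equivariant finite $C^\infty$-covering $M\to G/Q$ with $Q$ parabolic.
\end{enumerate}
\end{corollary}

Part (ii) was conjectured by Brown, Rodriguez Hertz and Wang (see \cite[Conj.~1.8]{BRHW1} and \cite[Sec.~2]{BRHW3}), who proved it for split groups and for certain non-split ones.

As in \cite{NZ,BRHW1,BFH1}, we work with measures on the suspension of the action that are invariant under a Cartan subgroup. The arguments of \cite{BRHW3,ABZ} use bounds on the dimension, or a semi-conjugacy, to control the Lyapunov exponents of these measures. Here the exponents and the entropy in the fibres are arbitrary. We produce symmetries of leafwise measures, an idea going back to Katok and Spatzier \cite{KSp} and, in the non-uniform setting, to \cite{KKRH}. The symmetries arise as commutators, by a non-linear form of the high entropy method of Einsiedler and Katok \cite{EK}. They give smoothness along each root subgroup. We combine the root directions by an induction which passes from the action to its jet bundles. Finally, minimality of $G/P$ turns the resulting local information into continuity.

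We do not treat irreducible lattices in groups with rank-one factors, nor actions of finite smoothness. We also do not know whether every minimal smooth action without invariant measures fibres smoothly over a flag manifold.

\subsection*{Organisation of the paper}
Section \ref{sec:susp} collects the facts that we need from smooth ergodic theory. In Section \ref{sec:proj} we construct polynomial coordinates and projection maps on invariant leaves, and in Section \ref{sec:prod} we show that the projections preserve leafwise measures. Section \ref{sec:sym} produces the symmetries, and Section \ref{sec:smooth} decomposes invariant measures into smooth pieces. The results stated above are proved in Section \ref{sec:final}. Section \ref{sec:ex} contains examples concerning the hypotheses.

\section{Suspensions and invariant foliations}\label{sec:susp}

\subsection{Flag manifolds and suspensions}
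Fix an Iwasawa decomposition $G=KAN$ with $AN\subset P$, and let $N^-$ be the unipotent subgroup opposite to $N$. For $\lambda\in\mathfrak a^*$ and $a\in A$ we write $\lambda(a)=\lambda(\log a)$. The restricted root spaces are denoted by $\g_\alpha$. Let $F=G/P$, and let $\nu$ be the $K$-invariant probability measure on $F$. Every $G/Q$ is a $\Gamma$-boundary, and $\Gamma$ contains $\R$-regular elements, which have sinks in $G/Q$ (see \cite{Fur,Mar}). By amenability, every non-empty closed invariant set $\Lambda\subset M$ admits a boundary map with values in $\Prob(\Lambda)$ \cite[4.3.9]{Zim}.

The \emph{suspension} of a smooth $\Gamma$-action on a closed manifold $M$ is the $G$-space
$$
X=(G\times M)/\Gamma,\qquad (g,p)\gamma=(g\gamma,\gamma^{-1}p).
$$
It is a bundle $\pi:X\to G/\Gamma$ with fibre $M$. Conversely, every smooth $G$-equivariant bundle over $G/\Gamma$ whose fibre is a closed manifold is a suspension. Let $m$ be the invariant probability measure on $G/\Gamma$. A boundary map $\beta$ defines a probability measure $\mu_\beta$ on $X$ whose lift to $G\times M$ is
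\begin{equation}\label{eq:lift}
\int_G\delta_g\otimes\beta(g^{-1}P)\,dg.
\end{equation}
The measures $\mu_\beta$ are exactly the $P$-invariant probability measures on $X$, and they project to $m$.

\begin{definition}
A probability measure $\mu$ on a suspension is \emph{admissible} if it is $A$-invariant, $A$-ergodic, and $\pi_*\mu=m$.
\end{definition}

Since $m$ is $A$-ergodic, almost all $A$-ergodic components of $\mu_\beta$ are admissible. Until the end of Section \ref{sec:smooth}, $\mu$ is an arbitrary admissible measure.

\subsection{Invariant foliations}\label{ss:fol}
Pesin theory applies to $\mu$ even if $\Gamma$ is not cocompact. Indeed, by \cite{LMR} there are a metric and charts on $X$ for which the logarithms of the sizes of the charts, and of the $C^l$-norms of any given element of $G$ in them, are $O(1+d(\pi(x),e\Gamma))$. This function is in $L^s(m)$ for all $s<\infty$; see \cite[Sec.~2]{BRHW1}.

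Let $\cL\subset\mathfrak a^*$ be the finite set of non-zero Lyapunov functionals of $A$ on $TX$ \cite[Thm.~2.4]{BRHW2}. It contains all the roots. The elements of $A$ that are ergodic for $\mu$ are dense \cite{PS}, and we always take \emph{ergodic elements} from a fixed countable dense set of them. A point is \emph{typical} if it lies in a set of full measure, which we allow ourselves to shrink countably many times.

By a \emph{cone} we mean a convex subset $C$ of $\mathfrak a^*\setminus\{0\}$ invariant under positive scalars; a ray is an example. An element $b\in A$ \emph{expands} $C$ if $\lambda(b)>0$ for all $\lambda\in\cL\cap C$. Let $U^C$ be the unipotent group with Lie algebra $\bigoplus_{\alpha\in C}\g_\alpha$. The set $\cL\cap C$ is cut out of $\cL$ by finitely many inequalities $\lambda(a_i)>0$. Intersecting the unstable foliations of the $a_i$ gives a measurable $A$-invariant foliation $W^C$, which depends only on $\cL\cap C$ and increases with it. For typical $x$ the following holds (see \cite[Sec.~4]{BRHW2}, and \cite{BP,KS} for higher derivatives).
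\begin{enumerate}
\item[(P1)] The leaf $W^C(x)$ is an injectively immersed $C^\infty$ Euclidean space, tangent at $x$ to the sum of the Oseledets spaces with exponents in $C$. If $y\in W^C(x)$ is typical, then $W^C(y)=W^C(x)$.
\item[(P2)] For all $l$ and $\epsilon>0$ there is $L$ such that, for all $a\in A$, the disc of radius $L^{-1}e^{-\epsilon|a|}$ about $ax$ in $W^C(ax)$ is a graph over its tangent space with $C^l$-norm at most $Le^{\epsilon|a|}$.
\item[(P3)] If $\lambda(b)>\lambda_0>0$ for all $\lambda\in\cL\cap C$, then on compact subsets of $W^C(x)$ the map $b^{-n}$, written in the graph coordinates at $b^{-n}x$, is $O(e^{-\lambda_0n})$ in every $C^l$-norm.
\end{enumerate}
Leaves always carry their own manifold topology. A smooth equivariant bundle map between suspensions which takes one admissible measure to another maps leaves smoothly into leaves. In particular, $\pi$ maps $W^C(x)$ into the orbit $U^C\pi(x)$, which is free. So there is a smooth map
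$$
u_x:W^C(x)\to U^C,\qquad \pi(w)=u_x(w)\pi(x),
$$
and $u_y(w)=u_x(w)u_x(y)^{-1}$ for typical $y\in W^C(x)$.

\subsection{Leafwise measures and entropy}
We denote by $\mu^C_x$ the leafwise measure of $\mu$ on $W^C(x)$. It is a Radon measure defined up to a scalar, and for typical $x$ it depends only on the leaf and gives full measure to the typical points.

Let $b$ be an ergodic element expanding $C$. There is a measurable partition $\xi$ whose typical atoms are open relatively compact subsets of the leaves, and such that $b^{-1}\xi$ refines $\xi$ (take the interiors of the atoms in the usual construction \cite{LY,BRHW2}). We call $\xi$ \emph{adapted}, and write $\xi_n=b^{-n}\xi$. By recurrence and (P3), the diameter of $\xi_n(x)$ decays exponentially as $n\to+\infty$, and the sets $\xi_n(x)$ exhaust $W^C(x)$ as $n\to-\infty$. The conditional measure $\mu^\xi_x$ is the normalised restriction of $\mu_x^C$ to $\xi(x)$. The entropy $h(b,C)=H_\mu(\xi_1|\xi)$ is finite and independent of $\xi$, and the ergodic theorem gives
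\begin{equation}\label{eq:smb}
-\frac1n\log\mu^\xi_x(\xi_n(x))\to h(b,C).
\end{equation}

\begin{theorem}[{\cite[Cor.~13.2, Thm.~13.6]{BRHW2}}]\label{th:ent}
Let $b$ be an ergodic element expanding $C$.
\begin{enumerate}
\item[(i)] $h(b,C)=\sum_\chi h(b,\chi)$, the sum being over the rays $\chi\subset C$.
\item[(ii)] Suppose that $C=\chi$ is a ray containing a root. Let $\xi$ be adapted to $W^\chi$, let $\eta$ be the pull-back to $X$ of a partition of $(G/\Gamma,m)$ adapted to the $U^\chi$-orbits, and let $\mathcal F$ be the partition into fibres of $\pi$. Then
$$
h(b,\chi)=H_\mu(\eta_1|\eta)+H_\mu(\xi_1|\xi\vee\mathcal F).
$$
\end{enumerate}
\end{theorem}

\section{Projection maps}\label{sec:proj}

We first put polynomial coordinates on the leaves. This is a version of the non-stationary normal forms of \cite{GK,KS,Mel}, expressed through spaces of functions as in \cite{BEFRH}. We include a proof in order to have exactly the statement we need.

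\begin{proposition}\label{p:nf}
Let $C$ be a cone and $W=W^C$. There are measurable $A$-equivariant families of finite-dimensional normed spaces $\cP_\omega(x)\subset C^\infty(W(x))$, $\omega\in\mathfrak a^*$, such that the following holds for typical $x$.
\begin{enumerate}
\item[(i)] $\|f\circ a\|=e^{\omega(a)+o(|a|)}\|f\|$, uniformly in $f\in\cP_\omega(x)$.
\item[(ii)] Let $\mathcal Q$ be a measurable finite-dimensional normed bundle with a linear $A$-action having the growth in {\rm(i)}. Then every measurable equivariant family of linear maps $\mathcal Q(x)\to C^\infty(W(x))$ takes values in $\cP_\omega(x)$ almost everywhere.
\item[(iii)] List the exponents in $C$ with multiplicity as $\lambda_1,\dots,\lambda_k$. There are $f_i\in\cP_{\lambda_i}(x)$ with independent differentials at $x$. For any such functions, $(f_1,\dots,f_k):W(x)\to\R^k$ is a diffeomorphism taking $x$ to $0$, and $\cP_\omega(x)$ is spanned by the monomials $\prod f_i^{n_i}$ of weight $\sum n_i\lambda_i=\omega$.
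\item[(iv)] If $y\in W(x)$ is typical and $b$ is an ergodic element expanding $C$, then
$$
\cP_\omega(y)\subset\bigoplus_{\omega'(b)\le\omega(b)}\cP_{\omega'}(x).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an ergodic $b$ and $\lambda_0$ as in (P3). Given $\omega$, take $r\ge1$ with $r\lambda_0>\omega(b)$. Let $J(x)$ be the space of $r$-jets at $x$ of functions on $W(x)$. It is a quotient of the space of jets of functions on $X$, so the Oseledets theorem applies to it. Its exponents are the sums of at most $r$ of the $\lambda_i$, with repetitions. Let $J_\omega(x)$ be the Oseledets space with exponent $\omega$, which may be zero.

For $f\in J_\omega(x)$, let $g_n$ be the polynomial of degree at most $r$, in the graph coordinates at $b^{-n}x$, which represents the jet $f\circ b^n$. The function $R_n=g_{n+1}\circ b^{-1}-g_n$ has zero $r$-jet at $b^{-n}x$. For all $l$ and $\epsilon>0$, its $C^l$-norm on a disc of radius comparable to $e^{-\epsilon n}$ is $O(e^{(\omega(b)+\epsilon)n})$, by (P2). By (P3), the $C^l$-norm of $R_n\circ b^{-n}$ on a compact subset of $W(x)$ is $O(e^{(\omega(b)+\epsilon-r\lambda_0)n})$. Hence $g_n\circ b^{-n}$ converges to a smooth function $\hat f$ on $W(x)$ with jet $f$. The lift $f\mapsto\hat f$ is linear and $b$-equivariant. Let $\cP_\omega(x)$ be its image, with the norm of $J_\omega(x)$.

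Let $\mathcal Q$ be as in (ii), and let $L_x:\mathcal Q(x)\to C^\infty(W(x))$ be a measurable $b$-equivariant family whose values have zero $r$-jet at $x$. Consider the times $n$ at which $b^{-n}x$ returns to a set where $L$ is bounded in the $C^r$-norm on the unit ball. At these times equivariance gives $(L_xf)(w)=O(e^{(\omega(b)-r\lambda_0)n+o(n)})$. So $L=0$. This uniqueness shows that the lift is $A$-equivariant, which gives (i). It also gives (ii): by recurrence, a measurable equivariant map $\mathcal Q\to J$ takes values in $J_\omega$, and we may subtract the lift of the jet. By (ii), the spaces $\cP_\omega$ do not depend on $r$ or $b$, and $\cP_\omega\cP_{\omega'}\subset\cP_{\omega+\omega'}$.

Functions of non-zero weight vanish at $x$, and the $f_i$ in (iii) exist because the differential maps $J(x)$ equivariantly onto the cotangent space. The monomials of degree at most $r$ in the $f_i$ form a basis of $J(x)$, so those of weight $\omega$ span $\cP_\omega(x)$. Any two choices of the $f_i$ therefore differ by a polynomial automorphism. Choose $\Phi_x=(f_1,\dots,f_k)$ measurably in $x$. Then
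$$
\Phi_{b^{-n}x}\circ b^{-n}=P_n\circ\Phi_x
$$
for polynomial automorphisms $P_n$ of $\R^k$. Consider the returns of $b^{-n}x$ to a set on which the $f_i$ have bounded norms, and $\Phi$ embeds a ball of fixed radius onto a set containing a fixed ball about $0$. By (P3), $\Phi_x$ is an embedding on every relatively compact open set. By (i), the coefficients of $P_n$ tend to zero at these times, so $\Phi_x$ is onto. This proves (iii).

For (iv), take a set of measure greater than $1/2$ on which the maps $\Phi$, their local inverses, and the unit vectors of $\cP_\omega$ have bounded $C^{r+1}$-norms on balls of fixed radius. Both $b^{-n}x$ and $b^{-n}y$ lie in this set for infinitely many $n$, and their distance in the leaf tends to zero. For $f\in\cP_\omega(y)$ and such $n$, expand $f\circ b^n$ to order $r$ in the coordinates $\Phi_{b^{-n}x}$. The Taylor coefficients and the constant in the remainder are at most $e^{\omega(b)n+o(n)}$. Now compose with $b^{-n}$. On compact sets the remainder tends to zero by (P3), and the terms of weight $\omega'$ with $\omega'(b)>\omega(b)$ tend to zero by (i). So $f$ is a locally uniform limit of elements of the finite-dimensional space in (iv).
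\end{proof}

A ray $\chi\subset C$ is \emph{extreme} if $C'=C\setminus\chi$ is convex. For the rest of this section and in the next one we fix such a ray and write
$$
W=W^C,\qquad T=W^\chi,\qquad V=W^{C'}.
$$
Note that $U^C=U^\chi\ltimes U^{C'}$. Some element of $A$ is annihilated by $\chi$ and expands $C'$. Perturbing it, we fix an ergodic element $b$ expanding $C$ such that
\begin{equation}\label{eq:slow}
\lambda(b)<\lambda'(b)\quad\text{for all $\lambda\in\cL\cap\chi$ and $\lambda'\in\cL\cap C'$.}
\end{equation}
Write the coordinates on $W(x)$ given by Proposition \ref{p:nf} as $(t,v)$, where $t$ consists of those with weights in $\chi$. By parts (ii) and (iii) of the proposition, $v$ vanishes on $T(x)$ and $t$ is a global coordinate system there. The same holds for $V(x)$ with the roles exchanged. Thus $T(x)=\{v=0\}$ and $V(x)=\{t=0\}$. We define the \emph{projection map}
$$
q_x:W(x)\to T(x),\qquad q_x(t,v)=(t,0).
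$$
The functions with weights in $\chi$ are polynomials in $t$. Hence $q_x$ does not depend on the choice of coordinates and is $A$-equivariant.

\begin{lemma}\label{l:proj}
There is an integer $r$ such that for typical $x$ and typical $y\in W(x)$:
\begin{enumerate}
\item[(i)] The maps $q_x$ and $q_y$ have the same fibres, and the fibre through $y$ is $V(y)$. In the coordinates $(t,v)$ at $x$, the leaf $T(y)$ is the graph of a polynomial map in $t$ of degree at most $r$.
\item[(ii)] If $y\in V(x)$, then $\cP_\omega(y)=\cP_\omega(x)$ for all $\omega\in\chi$.
\item[(iii)] $u_x(q_xw)\equiv u_x(w)$ modulo $U^{C'}$ for all $w\in W(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:slow} and Proposition \ref{p:nf}(iv), the $t$-coordinates at $x$ and at $y$ are polynomials of bounded degree in each other. The $v$-coordinates at $x$ are polynomials of bounded degree in all the coordinates at $y$. This gives (i).

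For (ii), write $f\in\cP_\omega(x)$ as a sum of components $f_{\omega'}\in\cP_{\omega'}(y)$. By Proposition \ref{p:nf}(iv), applied to the $t$-coordinates, only the weights $\omega'=s\omega$ with $0\le s\le1$ occur. Choose an ergodic element $a$ which expands $C'$ and satisfies $\omega(a)<0$. The points $a^{-n}x$ and $a^{-n}y$ approach each other within their leaf. On a set of measure greater than $1/2$, the norm on the sum of the relevant spaces $\cP_{\omega'}$ is comparable to the supremum norms on the balls of radii $1$ and $2$. At the common return times to this set we get $\|f_{\omega'}\circ a^n\|=O(\|f\circ a^n\|)$. So $f_{\omega'}\ne0$ implies $\omega'(a)\le\omega(a)$, that is, $\omega'=\omega$. The opposite inclusion follows by symmetry.

Finally, the exponential coordinates of $u_x$ modulo $U^{C'}$ are equivariant families of functions with weights in $\chi$. By Proposition \ref{p:nf}(ii) they are functions of $t$, which is (iii).
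\end{proof}

For typical $y\in W(x)$ we denote by
$$
\sigma_{x,y}=q_y|_{T(x)}:T(x)\to T(y)
$$
the inverse of $q_x|_{T(y)}$. If $y\in V(x)$, then Lemma \ref{l:proj} shows that $\sigma_{x,y}$ preserves the weights of polynomials, and that
\begin{equation}\label{eq:hol}
\sigma_{x,y}(x)=y,\qquad u_y\circ\sigma_{x,y}=u_x.
\end{equation}

\section{Product structure}\label{sec:prod}

For homogeneous actions, the next proposition is the product lemma of Einsiedler and Katok \cite{EK} and Lindenstrauss \cite{Lin}; see also \cite{EL}. Their proof uses an element acting isometrically along $T$. We have no such element, and argue with entropy instead.

\begin{proposition}\label{p:prod}
For typical $x$ and typical $y\in W(x)$, we have $(\sigma_{x,y})_*\mu^\chi_x\propto\mu^\chi_y$. Moreover,
\begin{align}
\mu^C_x&\propto\int_{V(x)}(\sigma_{x,z})_*\mu^\chi_x\,d\mu^{C'}_x(z),\label{eq:prod1}\\
\mu^C_x&\sim\int_{T(x)}\mu^{C'}_y\,d\mu^\chi_x(y),\label{eq:prod2}
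\end{align}
where $\sim$ means that the two measures have the same null sets.
\end{proposition}

We may assume that $T$ and $V$ have positive dimension. Let $\xi$ be adapted to $W$. Intersecting its atoms with the leaves of $T$ and of $V$ gives partitions $\zeta$ and $\xi'$ adapted to $T$ and $V$. Consider the probability measures
$$
\bar\mu^{\,n}_x=(q_x)_*\mu_x^{\xi_{-n}}
$$
on $T(x)$. We will show that, after rescaling, a subsequence of them converges to $\mu^\chi_x$. The first step is a counting argument in the manner of Ledrappier and Young \cite{LY}.

\begin{lemma}\label{l:count}
For almost every $x$,
$$
\liminf_{n\to\infty}\frac1n\log\frac{\bar\mu^{\,0}_x(\zeta_n(x))}{\mu^\zeta_x(\zeta_n(x))}\ge0.
$$
\end{lemma}

\begin{proof}
For $w\in W(x)$, let $|w|_x$ be the maximum of $|f(w)|^{1/\lambda(b)}$ over $\lambda\in\cL\cap\chi$ and unit vectors $f\in\cP_\lambda(x)$. Then $|q_xw|_x=|w|_x$, and $|b^nw|_{b^nx}=e^{n+o(n)}|w|_x$ uniformly in $w$. The atoms of $\xi$ are relatively compact, those of $\zeta$ are open, and the gaps between returns to a set of positive measure are $o(n)$. Therefore
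$$
\xi_n(y)\subset\{|w|_y\le e^{-n+o(n)}\},\qquad \zeta_n(x)\supset\{w\in T(x):|w|_x\le e^{-n-o(n)}\}.
$$
If $y\in V(x)$ is typical, then $|\cdot|_x$ and $|\cdot|_y$ are comparable by Lemma \ref{l:proj}(ii).

Fix $\epsilon\in(0,1)$. By the above and \eqref{eq:smb}, there are $n_0$ and a set $E$ with $\mu^{\xi'}_x(E)\ge1/2$ such that for $y\in E$ and $n\ge n_0$,
\begin{gather*}
q_x(\xi_n(y))\subset\zeta_{\lfloor(1-\epsilon)n\rfloor}(x),\\
\mu^\xi_x(\xi_n(y))\ge e^{-n(h(b,C)+\epsilon)},\qquad \mu^{\xi'}_x(\xi_n(y))\le e^{-n(h(b,C')-\epsilon)}.
\end{gather*}
By the last inequality, $E$ meets at least $\frac12e^{n(h(b,C')-\epsilon)}$ atoms of $\xi_n$. Hence
$$
\bar\mu^{\,0}_x(\zeta_{\lfloor(1-\epsilon)n\rfloor}(x))\ge\tfrac12e^{-n(h(b,C)-h(b,C')+2\epsilon)}.
$$
By Theorem \ref{th:ent}(i), $h(b,C)-h(b,C')=h(b,\chi)$. It remains to let $\epsilon\to0$ and to apply \eqref{eq:smb} to $\zeta$.
\end{proof}

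The second step is a standard estimate with Hellinger affinities.

\begin{lemma}\label{l:hell}
Let $\theta,\theta'$ be probability measures, and let $\mathcal A_k$ be successively finer countable families of disjoint sets, each covering a set of full $\theta$-measure. Suppose that, for $\theta$-almost every $x$, the ratios $R_k(x)=\theta'(\mathcal A_k(x))/\theta(\mathcal A_k(x))$ satisfy $\liminf\frac1k\log R_k(x)\ge0$. Then the Ces\`aro means of
$$
d_k(x)=\sum_{E\in\mathcal A_{k+1}}\big|\theta(E\,|\,\mathcal A_k(x))-\theta'(E\,|\,\mathcal A_k(x))\big|
$$
tend to zero $\theta$-almost everywhere.
\end{lemma}

\begin{proof}
The hypothesis implies that all $R_k$ are positive. Put
$$
\rho_k(x)=\sum_{E\in\mathcal A_{k+1}}\sqrt{\theta(E\,|\,\mathcal A_k(x))\,\theta'(E\,|\,\mathcal A_k(x))}\in(0,1].
$$
Then $\sqrt{R_k}/\prod_{i<k}\rho_i$ is a positive martingale for $\theta$, so it is almost surely bounded. Hence $\sum_{i<k}(-\log\rho_i)=o(k)$. The Cauchy--Schwarz inequality gives $d_k^2\le8(1-\rho_k)$, and the lemma follows.
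\end{proof}

\begin{proof}[Proof of Proposition \ref{p:prod}]
For $j\ge1$ put
$$
D_{j,n}(x)=\sum_{E\in\zeta_j,\;E\subset\zeta_{-j}(x)}\big|\mu^\chi_x(E\,|\,\zeta_{-j}(x))-\bar\mu^{\,n}_x(E\,|\,\zeta_{-j}(x))\big|.
$$
The measure $\bar\mu^{\,0}_x$ depends only on the atom $\zeta(x)$. So by Lemma \ref{l:count} we may apply Lemma \ref{l:hell} with $\theta=\mu^\zeta_x$, $\theta'=\bar\mu^{\,0}_x$ and $\mathcal A_k=\zeta_{2jk}$. By equivariance, $d_k(x)=D_{j,n}(b^nx)$ for $n=2jk+j$. Integrating, we see that for each $j$ the functions $D_{j,n}$ tend to zero in measure along a sequence $n\to\infty$. By the Borel--Cantelli lemma, we can choose $n_j\to\infty$, independent of $x$, so that almost everywhere
$$
D_{j,n_j}(x)\,\frac{\mu^\chi_x(\zeta_{-j}(x))}{\mu^\chi_x(\zeta(x))}\to0.
$$
Choose $c_j(x)$ so that $c_j(x)\bar\mu^{\,n_j}_x$ and $\mu^\chi_x$ give the same mass to $\zeta_{-j}(x)$. The total discrepancy between these measures on the atoms of $\zeta_j$ in $\zeta_{-j}(x)$ then tends to zero, and so does the mass of the rest of $\zeta_{-j}(x)$. The sets $\zeta_{-j}(x)$ exhaust $T(x)$, and $\operatorname{diam}\zeta_j(w)\to0$ for $\mu^\chi_x$-almost every $w$. Therefore
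$$
c_j(x)\bar\mu^{\,n_j}_x\to\mu^\chi_x
$$
on compactly supported continuous functions. If $y\in W(x)$ is typical, then $\xi_{-n}(y)=\xi_{-n}(x)$ for large $n$, so that $\bar\mu^{\,n}_y=(\sigma_{x,y})_*\bar\mu^{\,n}_x$. Passing to the limit proves the first assertion.

The typical $T$-leaves in $W(x)$ are disjoint polynomial sections $\sigma:T(x)\to W(x)$ of $q_x$. They form a countably generated partition, and we have just shown that the conditional measures of $\mu^C_x$ on them are proportional to $\sigma_*\mu^\chi_x$. Hence $\mu^C_x$ is the image of a product measure $\mu^\chi_x\times\theta$ under the injective map $(t,\sigma)\mapsto\sigma(t)$. Disintegrating over $t$ gives \eqref{eq:prod2}. It also shows that for almost every $t$ the leafwise measure on the $V$-leaf $q_x^{-1}(t)$ is the image of $\theta$ under $\sigma\mapsto\sigma(t)$. So \eqref{eq:prod1} holds at $\mu^C_x$-almost every point of the leaf, and hence $\mu$-almost everywhere.
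\end{proof}

\section{Existence of many symmetries}\label{sec:sym}

In this section we use the assumption that every simple factor of $G$ has rank at least two.

\begin{proposition}\label{p:sym}
Let $\chi$ be a ray containing a root. For typical $x$ there are a Lie group $S$ acting smoothly on $W^\chi(x)$ and a surjective smooth anti-homomorphism $\tau:S\to U^\chi$ such that for all $h\in S$ and $w\in W^\chi(x)$,
\begin{equation}\label{eq:sym}
h_*\mu^\chi_x\propto\mu^\chi_x,\qquad u_x(hw)=u_x(w)\tau(h).
\end{equation}
\end{proposition}

\begin{proof}
Write $T=W^\chi$, and let $\delta$ be the shortest root in $\chi$. Filter the polynomials on $T(x)$ by the spaces $\bigoplus_{s\le s_0}\cP_{s\delta}(x)$. By Proposition \ref{p:nf}(iv), this filtration is the same for all typical points of the leaf. In the coordinates of Proposition \ref{p:nf}(iii), the diffeomorphisms preserving it are block triangular polynomial maps of bounded degree, and they form a Lie group. Let $S$ be the closed subgroup of those which satisfy \eqref{eq:sym} for some $\tau(h)\in U^\chi$. We have to show that $\tau$ is onto.

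The irreducible component of the root system containing $\delta$ has rank at least two. So there is a root $\alpha$, not proportional to $\delta$, with $\langle\alpha,\delta\rangle>0$. A non-zero $Y\in\g_\alpha$ lies in an $\mathfrak{sl}_2$-triple for which $\g_\delta$ has positive weight. Hence $\alpha'=\delta-\alpha$ is a root, and
\begin{equation}\label{eq:bracket}
[Y,\g_{\alpha'}]=\g_\delta.
\end{equation}
In the same way $[\g_\delta,\g_\delta]=\g_{2\delta}$, so $\g_\delta$ is the abelianisation of the nilpotent group $U^\chi$. Denote the abelianisation map by a bar. It suffices to show that $\bar\tau$ maps the identity component $S^\circ$ onto $\g_\delta$.

Let $C$ be the cone spanned by $\alpha$ and $\alpha'$, and list its rays that meet $\cL$ in their angular order as $\chi_1\ni\alpha,\ \chi_2,\dots,\chi_k\ni\alpha'$. Then $\chi=\chi_j$ with $1<j<k$. Every $u\in U^C$ has unique expressions
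$$
u=u_k\cdots u_1=u'_1\cdots u'_k,\qquad u_i,u_i'\in U^{\chi_i},
$$
and $D(u)=\bar u'_j-\bar u_j$ is a polynomial map $U^C\to\g_\delta$. For $Y\in\g_\alpha$ and $Y'\in\g_{\alpha'}$, the Campbell--Hausdorff formula gives $D(\exp Y'\exp Y)=[Y',Y]$. By \eqref{eq:bracket}, $D$ is onto.

We claim that
\begin{equation}\label{eq:loop}
D(u_x(y))\in\bar\tau(S)\quad\text{for $\mu^C_x$-almost every $y$.}
\end{equation}
By repeated use of \eqref{eq:prod2}, $\mu^C_x$ has the same null sets as the distribution of the endpoint of a chain $x=x_0,x_1,\dots,x_k$ in which $x_i$ is chosen according to $\mu^{\chi_i}_{x_{i-1}}$. The same is true when the rays are used in the opposite order. So almost every $y$ is the endpoint of two chains of typical points, one for each order. The displacements of their steps in $G/\Gamma$ are the factors $u_i$ and $u_i'$ of $u=u_x(y)$.

To a step along $\chi_i$ with $i\ne j$ we attach the map $\sigma_{x_{i-1},x_i}:T(x_{i-1})\to T(x_i)$, defined by the cone spanned by $\chi$ and $\chi_i$. To the step along $\chi$ we attach the identity map of the leaf $T(x_{j-1})=T(x_j)$. Composing along the two chains gives diffeomorphisms $\Theta,\Theta':T(x)\to T(y)$. They preserve the filtrations, and by Proposition \ref{p:prod} they take $\mu^\chi_x$ to multiples of $\mu^\chi_y$. By \eqref{eq:hol},
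$$
u_y(\Theta w)=u_x(w)u_j^{-1},\qquad u_y(\Theta'w)=u_x(w)(u_j')^{-1}.
$$
Hence $h=(\Theta')^{-1}\Theta$ belongs to $S$ and $\tau(h)=u_j^{-1}u_j'$. This proves \eqref{eq:loop}.

Suppose that $\bar\tau(S^\circ)$ lies in the kernel of a non-zero linear form $\ell$ on $\g_\delta$. As $S$ has countably many components, \eqref{eq:loop} shows that $(u_x)_*\mu^C_x$ is carried by countably many level sets of the non-constant polynomial $\ell\circ D$. On the other hand, by Lemma \ref{l:alg} below, the distribution of each $u_i$, given the earlier steps of the chain, vanishes on proper algebraic subsets of $U^{\chi_i}$. By Fubini's theorem, a non-zero polynomial in $(u_1,\dots,u_k)$ is then almost surely non-zero. This is a contradiction.
\end{proof}

We still owe the following lemma. It is where the fact that $\mu$ projects to Haar measure does its main work.

\begin{lemma}\label{l:alg}
Let $\chi$ be a ray containing a root. For typical $x$ and every proper real algebraic subset $Z$ of $U^\chi$, we have $\mu^\chi_x(u_x^{-1}Z)=0$.
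\end{lemma}

\begin{proof}
Take $b$, $\xi$ and $\eta$ as in Theorem \ref{th:ent}(ii), with $\xi$ refining $\eta$. The partitions $\eta_n$ increase to $\mathcal F$, so
\begin{align*}
n\,h(b,\chi)=H_\mu(\xi_n|\xi)&=H_\mu(\eta_n|\xi)+\sum_{i=1}^nH_\mu(\xi_1|\xi\vee\eta_i)\\
&=H_\mu(\eta_n|\xi)+nH_\mu(\xi_1|\xi\vee\mathcal F)+o(n).
\end{align*}
By Theorem \ref{th:ent}(ii), $H_\mu(\eta_n|\eta)-H_\mu(\eta_n|\xi)=o(n)$. This difference is the integral of the relative entropy
$$
I_n(x)=\sum_{E\in\eta_n}\mu^\xi_x(E)\log\frac{\mu^\xi_x(E)}{\mu^\eta_x(E)}\ge0.
$$
By Fatou's lemma, $\liminf I_n(x)/n=0$ for almost every $x$. Fix such a point, and identify $\pi(\eta(x))$ with a bounded open subset of $U^\chi$. Then $\mu^\eta_x$ projects to normalised Haar measure on this set.

Suppose that $\mu^\xi_x(u_x^{-1}Z)=2s>0$. For a small $c>0$, let $Z_n$ be the union of the atoms of $\eta_n$ in $\eta(x)$ whose projections meet $Z$ and have diameter at most $e^{-cn}$. Then $\mu^\xi_x(Z_n)\ge s$ for large $n$, whereas $\mu^\eta_x(Z_n)=O(e^{-cn})$ because $Z$ has positive codimension. By convexity,
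$$
I_n(x)\ge-\mu^\xi_x(Z_n)\log\mu^\eta_x(Z_n)-\log2\ge scn-O(1),
$$
a contradiction. So the lemma holds with $\mu^\xi_x$ in place of $\mu^\chi_x$. Countably many typical atoms carry $\mu^\chi_x$, and a change of base point alters $u_x$ by a right translation, so the lemma follows.
\end{proof}

\section{Smoothness along foliations}\label{sec:smooth}

\begin{definition}
Let $C$ be a cone. A \emph{$C$-plaque} is a $C^\infty$-map $\phi:O\to W^C(x)$, where $x$ is typical and $O\subset U^C$ is open, such that $u_x\circ\phi=\mathrm{id}$. We also use this name for the image under $\phi$ of the Haar measure of $O$.
\end{definition}

Changing the base point $x$ within the leaf only reparametrises a plaque by a right translation. The main result of this section is

\begin{theorem}\label{th:plaque}
For every cone $C$, every admissible measure is an integral of $C$-plaques.
\end{theorem}

Decompositions of $\mu$ correspond to decompositions of its leafwise measures, as follows. Let $\xi$ be adapted to $W^C$. Its atoms are open in the leaves, so the restriction of a plaque to an atom is a plaque. If almost every $\mu^C_x$ is an integral of plaques, then so are the measures $\mu^\xi_x$, and hence so is $\mu$. (Here and below, choices depending on a parameter are made measurably by the Jankov--von Neumann selection theorem.) Conversely, suppose that $\mu$ is an integral of plaques. Almost every one of them is carried by countably many atoms. Cutting the plaques along the atoms and disintegrating over $\xi$, we write $\mu^\xi_x$, and hence $\mu^C_x$, as an integral of restrictions of the given plaques.

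\begin{lemma}\label{l:ray}
Let $\chi$ be a ray containing a root. For typical $x$, the measure $\mu^\chi_x$ is an integral of $\chi$-plaques.
\end{lemma}

\begin{proof}
Let $S$ and $\tau$ be as in Proposition \ref{p:sym}, and let $u\mapsto h_u$ be a smooth section of $\tau$ defined near the closure of a small open ball $O\subset U^\chi$. By \eqref{eq:sym},
$$
\mu^\chi_x\propto\int_O(h_u)_*\mu^\chi_x\,du=\int\Big(\int_O\delta_{h_uw}\,du\Big)\,d\mu^\chi_x(w).
$$
Since $u_x(h_uw)=u_x(w)u$, the inner integral is a plaque over $u_x(w)O$.
\end{proof}

We would like to assemble these plaques using \eqref{eq:prod1}. The difficulty is that the leaf $T(z)$ depends only measurably on $z$. However, within $W(x)$ it is determined by a finite jet. This jet is a point of another suspension, to which the inductive hypothesis applies.

\begin{proof}[Proof of Theorem \ref{th:plaque}]
We use induction on the number of roots in $C$, for all suspensions and all admissible measures at once. If there are no roots, the plaques are Dirac masses and there is nothing to prove. Otherwise, we may replace $C$ by the cone spanned by its roots, since this keeps $U^C$ and shrinks the leaves. Then $C$ has an extreme ray $\chi$ containing a root. We use the notation $C'$, $W$, $T$, $V$ of Section \ref{sec:proj}, and take $r$ as in Lemma \ref{l:proj}.

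Let $J^r(X)$ be the vector bundle of $r$-jets of functions on $X$. For typical $x$, let $j(x)\subset J^r_x(X)$ be the subspace of jets whose restriction to $T(x)$ is zero. Let $\tilde X\to X$ be the Grassmann bundle of subspaces of this dimension. It is a smooth $G$-equivariant bundle over $G/\Gamma$ with closed fibres, so it is a suspension. The section $j:X\to\tilde X$ is $A$-equivariant, so $j_*\mu$ is admissible. By induction, $j_*\mu$ is an integral of $C'$-plaques. Projecting them to $X$, we write $\mu$, and hence almost every $\mu^{C'}_x$, as an integral of $C'$-plaques $\phi:O'\to V(x)$ such that
\begin{equation}\label{eq:jet}
\text{$\phi(n)$ is typical for almost all $n$, and $j\circ\phi$ is equal almost everywhere to a smooth map.}
\end{equation}

Fix such a plaque, and let $\tilde\phi$ be the smooth map in \eqref{eq:jet}. Take $n_0$ with $\phi(n_0)$ typical and $\tilde\phi(n_0)=j(\phi(n_0))$. Extend the coordinates $(t,v)$ from a small neighbourhood of $\phi(n_0)$ in $W(x)$ to smooth functions on an open subset of $X$. For typical $w$ in this neighbourhood,
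$$
J^r_w(X)=j(w)\oplus\{\text{polynomials in $t$ of degree at most $r$}\}.
$$
By Lemma \ref{l:proj}(i), the polynomial whose graph is $T(w)$ is the component of the jet of $v$ in the second summand. This component is a smooth function of the point and of the complementary subspace. So near $n_0$ the map $n\mapsto\sigma_{x,\phi(n)}$ agrees almost everywhere with a smooth family $\sigma_n$ of polynomial sections of $q_x$. Almost every $n_0$ qualifies. After removing a relatively closed null set from $O'$, we may therefore assume that $\sigma_n$ is defined and smooth on all of $O'$.

Now let $\psi:O\to T(x)$ be a $\chi$-plaque, and define a smooth map on the open set $OO'\subset U^\chi\ltimes U^{C'}$ by
$$
\Psi(un)=\sigma_n(\psi(u))\in W(x).
$$
For almost every $n$, the point $\Psi(un)$ lies in $T(\phi(n))$, so that $u_x(\Psi(un))\in U^\chi n$. By Lemma \ref{l:proj}(iii), $u_x(\Psi(un))\equiv u$ modulo $U^{C'}$. Hence $u_x(\Psi(un))=un$ for almost every $n$, and by continuity for every $n$. Thus $\Psi$ is a $C$-plaque. The Haar measure of $U^C$ is $du\,dn$. Substituting into \eqref{eq:prod1} the decomposition of $\mu^\chi_x$ from Lemma \ref{l:ray} and the above decomposition of $\mu^{C'}_x$, we express $\mu^C_x$ as an integral of the plaques $\Psi$. This completes the induction.
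\end{proof}

\section{Completion of the proofs}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:cont}]
We begin with (ii). Apply Theorem \ref{th:plaque} to the $A$-ergodic components of $\mu_\beta$ and to the cone spanned by the negative roots, and lift the plaques to $G\times M$. This expresses the measure \eqref{eq:lift} as an integral of images of Haar measure under smooth maps of the form
$$
n\mapsto(ng,\phi(n)),\qquad n\in O\subset N^-.
$$
Multiply \eqref{eq:lift} by a non-negative right $K$-invariant function in $C_c(G)$ with integral one, and push it forward by $(g,p)\mapsto(g^{-1}P,p)$. The result is $\int\delta_z\otimes\beta(z)\,d\nu(z)$. The map $n\mapsto(ng)^{-1}P$ is a diffeomorphism of $N^-$ onto an open subset of $F$. So each plaque becomes the lift of a measure $f\,d\nu$ to the graph of a smooth map, defined on an open subset of $F$ on which $f\ge0$ is continuous. Writing $f=\int_0^\infty1_{\{f>s\}}\,ds$ and disintegrating over $F$, we obtain \eqref{eq:super}.

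For (i), let $\beta_0(z)$ denote the right hand side of \eqref{eq:super}, which is defined for every $z$. By Fatou's lemma, $z\mapsto\int f\,d\beta_0(z)$ is lower semicontinuous for every non-negative $f\in C(M)$. Let $Z\subset F\times\Prob(M)$ be the support of the image of $\nu$ under $z\mapsto(z,\beta(z))$. This set is compact and $\Gamma$-invariant, and it projects onto $F$. Every $(z,\theta)\in Z$ is a limit of points $(z_i,\beta_0(z_i))$, so $\theta\ge\beta_0(z)$. Hence, if $(z,\theta)$ and $(z,\theta')$ are in $Z$, then in total variation
$$
\|\theta-\theta'\|\le2\big(1-\beta_0(z)(M)\big).
$$
For $\epsilon>0$, the set of $z$ with $\beta_0(z)(M)>1-\epsilon$ is open and non-empty. By minimality, every point of $F$ can be moved into it by $\Gamma$. The total variation distance is $\Gamma$-invariant, so $\|\theta-\theta'\|\le2\epsilon$ over every point of $F$. Thus $Z$ is the graph of a map. This map is continuous because $Z$ is compact, and it equals $\beta$ almost everywhere.
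\end{proof}

From now on boundary maps are taken to be continuous, and hence equivariant everywhere. Note that on a minimal set an invariant semicontinuous function is constant.

\begin{proposition}\label{p:atom}
Let $\beta$ be a boundary map such that some $\beta(z)$ has an atom. Then there are $c>0$ and a minimal set $\hat F\subset F\times M$ such that $\hat F\to F$ is a finite covering and $\beta(z)(\{p\})=c$ for all $(z,p)\in\hat F$. The projection $\Lambda$ of $\hat F$ to $M$ is a $C^\infty$-submanifold, and there is an equivariant finite $C^\infty$-covering $\Lambda\to G/Q$ for some parabolic subgroup $Q\supset P$.
\end{proposition}

\begin{proof}
The function $(z,p)\mapsto\beta(z)(\{p\})$ is upper semicontinuous and $\Gamma$-invariant. Let $c$ be its maximum, and let $\hat F$ be a minimal subset of the compact set where $c$ is attained. The projection $\hat F\to F$ is locally injective, since two merging atoms would produce an atom of mass at least $2c$. So the cardinality of its fibres is upper semicontinuous, and hence constant. It follows that $\hat F\to F$ is a finite covering. We give $\hat F$ the smooth structure lifted from $F$, and denote by $\psi:\hat F\to M$ the second projection.

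Let $\beta'(z)$ be the uniform measure on the fibre of $\hat F$ over $z$. Apply Theorem \ref{th:cont}(ii) to the boundary map $\beta'$. For $\kappa$-almost every $\phi$, we have $(z,\phi(z))\in\hat F$ for almost all $z\in O_\phi$, and hence for all of them. So $\psi$ is smooth on a non-empty open set. By minimality, $\psi$ is smooth everywhere and has constant rank. Thus $\Lambda$ is a finite union of compact embedded discs, each lying in a larger open disc contained in $\Lambda$. One of these compact discs has interior in $\Lambda$, so $\Lambda$ is a submanifold near some point. By minimality it is a submanifold, and $\psi:\hat F\to\Lambda$ is a submersion.

Next we identify the kernel of $D\psi$. The space
$$
Y=\Gamma\backslash\{(g,p)\in G\times M:\ (gP,p)\in\hat F\}
$$
is a finite cover of $\Gamma\backslash G$, and the right action of $P$ preserves a finite measure of full support on it. Identifying the tangent spaces of $\hat F$ and $F$, we get a continuous $P$-equivariant map
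$$
k(g,p)=(Dg)^{-1}\ker D\psi_{(gP,p)}
$$
from $Y$ to a Grassmannian of $\g/\mathfrak p$, where $\mathfrak p$ is the Lie algebra of $P$. The only recurrent points of an element of $A$ in a Grassmannian are fixed points. So $k$ is $A$-invariant, by Poincar\'e recurrence. Since $A$ is ergodic on $\Gamma\backslash G$, the finite set of values of $k$ over a point of $\Gamma\backslash G$ is almost everywhere the same. By continuity, $k$ is locally constant. If $\mathfrak q/\mathfrak p$ is one of its values, then the left-invariant distribution on $G$ defined by $\mathfrak q$ is integrable, because locally it is tangent to the fibres of a submersion. Hence $\mathfrak q$ is the Lie algebra of a parabolic subgroup $Q\supset P$. In particular, $k$ is $P$-invariant. So it defines a continuous $\Gamma$-invariant function on $\hat F$, and is constant. Thus $\psi$ and the natural projection $\mathrm{pr}:\hat F\to G/Q$ have derivatives with the same kernel.

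It follows that the set $R(p)=\mathrm{pr}(\psi^{-1}(p))$ is finite for $p\in\Lambda$. It depends continuously on $p$, because $\psi$ is a proper submersion. Its cardinality is lower semicontinuous and invariant, hence constant. Any two points of $G/Q$ can be brought together by a sequence in $\Gamma$, so this constant is one. Therefore $\mathrm{pr}=R\circ\psi$ for an equivariant map $R:\Lambda\to G/Q$. This map is smooth since $\psi$ is a submersion, and it is a local diffeomorphism since the kernels agree. As $\Lambda$ is compact, $R$ is a finite covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Clearly (i) implies (ii). If (iii) holds, take an $\R$-regular element of $\Gamma$. Some power of it fixes a point of $\Lambda$ above its sink in $G/Q$, which gives (i).

Let $\beta:F\to\Prob(\Lambda)$ be a boundary map, continuous by Theorem \ref{th:cont}. Assume (ii). There are a non-empty open set $Y\subset\Lambda$ and elements $\gamma_i\in\Gamma$ such that the sets $\gamma_iY$ shrink to a point $p$. The translates of $Y$ cover $\Lambda$, so $\beta(z)(Y)>0$ for some $z$. We may assume that $\gamma_iz\to z'$. By continuity, $\beta(z')(\{p\})\ge\beta(z)(Y)>0$. The submanifold given by Proposition \ref{p:atom} is closed, invariant and contained in $\Lambda$, so it equals $\Lambda$. This proves (iii).

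If $\Lambda$ is a $\Gamma$-boundary, then the compact invariant set $\beta(F)$ contains a Dirac mass, and Proposition \ref{p:atom} again gives (iii). The pairs of distinct points in the same fibre of $\Lambda\to G/Q$ form a compact invariant set disjoint from the diagonal. By proximality it is empty, so the covering is a diffeomorphism. The converse holds because $G/Q$ is a $\Gamma$-boundary.
\end{proof}

For the corollary we need two known results about a suspension $X$.
\begin{enumerate}
\item[(a)] (Nevo and Zimmer \cite[Thm.~1]{NZ}) If an ergodic $P$-invariant probability measure $\mu$ on $X$ is not $G$-invariant, then $(X,\int_Kk_*\mu\,dk)$ has a measurable $G$-equivariant factor $G/Q$ with $Q\supset P$ a proper parabolic subgroup.
\item[(b)] (Brown, Fisher and Hurtado \cite{BFH1,BFH2}, in the form of \cite[Thm.~3.1]{ABZ}) Suppose that every $P$-invariant probability measure on $X$ is $G$-invariant, and that $\dim M$ is less than the least dimension $n(G)$ of a non-trivial real representation of $\g$. Then $\Gamma$ preserves a continuous Riemannian metric on $M$.
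\end{enumerate}
One always has $n(G)>v(G)$; see \cite[Sec.~1]{ABZ}.

\begin{proof}[Proof of Corollary \ref{c:dim}]
Let $\beta$ be a non-constant boundary map such that $\mu_\beta$ is $P$-ergodic, and let $\Pi:X\to G/Q$ be given by (a). We may assume that $\Pi$ is strictly equivariant on a $G$-invariant Borel set of full measure \cite[B.5]{Zim}, and this set has full $\mu_\beta$-measure. On it we have $\Pi([g,p])=gR(p)$ for a Borel map $R$ from a subset of $M$ to $G/Q$. The only $P$-invariant probability measure on $G/Q$ is the Dirac mass at $eQ$. Hence $R_*\beta(z)=\delta_{\mathrm{pr}(z)}$ for almost every $z$, where $\mathrm{pr}:F\to G/Q$ is the projection. By \eqref{eq:super}, for $\kappa$-almost every $\phi$,
$$
R\circ\phi=\mathrm{pr}\quad\text{almost everywhere on $O_\phi$.}
$$
Restrict $\phi$ to a box on which, in suitable coordinates, it is a linear projection onto an embedded disc $B_\phi\subset M$. By Fubini's theorem and continuity, $\mathrm{pr}$ is constant on the fibres of $\phi$ in this box. So there $\mathrm{pr}=R_\phi\circ\phi$ for a smooth submersion $R_\phi:B_\phi\to G/Q$, which equals $R$ almost everywhere on $B_\phi$. In particular,
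$$
\dim B_\phi\ge\dim G/Q\ge v(G).
$$

If a closed invariant set carries no invariant probability measure, we can choose $\beta$ as above with values in the measures on this set. Almost every $B_\phi$ is then contained in the set. This proves (i).

Now let $\dim M=v(G)$, and suppose that there is no invariant continuous metric. By (b) there is a map $\beta$ as above. Then $B_\phi$ is open in $M$, and $R_\phi$ is a local diffeomorphism. From fixed countable bases of $M$ and $F$, choose an open set $B\subset B_\phi$ on which $R_\phi$ is injective, and a non-empty open subset $O$ of the box with $\phi(O)\subset B$. The map $R_\phi|_B$ is determined by $R$. So $\phi|_O=(R_\phi|_B)^{-1}\circ\mathrm{pr}$ is determined by the pair $(B,O)$. There are countably many pairs, so the maps $\phi$ in a set of positive $\kappa$-measure coincide on a common open set. By \eqref{eq:super}, some $\beta(z)$ has an atom.

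Let $\Lambda$ and $\beta'$ be as in Proposition \ref{p:atom} and its proof. Since $\beta'\le c^{-1}\beta$ and $\mu_\beta$ is ergodic, $\beta'=\beta$. If $\Lambda$ were finite, the continuous map $\beta$ would take finitely many values, and would be constant. So $\Lambda$ covers a flag manifold of positive dimension, and $\dim\Lambda\ge v(G)=\dim M$. As $M$ is connected, $\Lambda=M$.
\end{proof}

\section{On the hypotheses}\label{sec:ex}

Theorems \ref{th:main} and \ref{th:cont} fail in rank one. Let $\Gamma$ be a free lattice in $\mathrm{PSL}_2(\R)$, and let it act on the circle as a Schottky group. The limit set $\Lambda$ is a $\Gamma$-boundary with many sinks, but it is a Cantor set. No boundary map with values in $\Prob(\Lambda)$ is continuous. Otherwise its image would be a minimal set containing a Dirac mass, and we would get a continuous map of the circle $G/P$ onto $\Lambda$.

In higher rank, Theorem \ref{th:cont} has no analogue for continuous actions on compact metric spaces. Take a Borel set $E\subset F$ with $0<\nu(E)<1$. The map
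$$
F\to\{0,1\}^\Gamma,\qquad z\mapsto(1_{\gamma E}(z))_{\gamma\in\Gamma}
$$
is measurable, equivariant, and not essentially constant. Since $F$ is connected, it does not agree almost everywhere with a continuous map.

Finally, a sink does not determine the whole manifold when the action is not minimal. The circle bundles over $G/P$ constructed in \cite[Sec.~7]{GS} have topological sinks. There the sink lies on an invariant section of the bundle, and this section is the flag manifold provided by Theorem \ref{th:main}.

\end{document}
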